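\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\co}{\mathsf{a}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dia}[1]{\langle #1 \rangle}
\newcommand{\lb}{{[\![}}
\newcommand{\rb}{{]\!]}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Sublinear torsion bounds over totally ramified number fields}
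\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over number fields of degree $d$ in which a fixed prime $p$ is totally ramified, the prime-to-$p$ torsion of an elliptic curve has order $O(d^{3/4})$. More generally, we save a power over the linear bound whenever the primes above $p$ are bounded in number and in norm. The main step is to verify Kamienny's criterion on $X_1(N)$ in degrees up to a constant times $N^{4/3}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Torsion over arbitrary fields}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Merel \cite{merel}, building on work of Mazur \cite{mazur} and Kamienny \cite{kamienny}, proved that $\#E(K)_\tors$ is bounded in terms of $d$. The explicit bounds of Oesterl\'e (see \cite{DKSS}) and Parent \cite{parent1999} are exponential in $d$, and the truth is expected to be far smaller. Hindry and Silverman \cite{HS} asked whether $\#E(K)_\tors$ is $O(d\log\log d)$, and whether it is $O(\sqrt{d\log\log d})$ for curves without complex multiplication. For points of prime order $N$ and large $d$, Derickx and Stoll \cite{DS} deduce the bound $N\le 3d+1$ from conjectures on the analytic ranks of newforms. This value is attained by CM curves whenever it is prime. Polynomial bounds are known if one restricts the curve, for instance to have integral \cite{HS} or rational \cite{CP} $j$-invariant.

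\subsection{Torsion over totally ramified fields}
Here we allow all curves and restrict the field. Merel's argument has two steps. The first shows that a point of large order $N$ forces multiplicative reduction above a small prime $p$. The second excludes this by Kamienny's criterion, which asks that the first $d$ Hecke translates of the winding element be independent modulo $p$. The exponential loss occurs in the first step, and it disappears when the residue fields above $p$ are small. The bound is then governed by the range in which the criterion holds.

Parent \cite{parent1999} verified the criterion on $X_0(N)$ for prime powers $N\gg d^6$, so for such fields his argument bounds prime-power orders by $O(d^6)$. VanderKam \cite{vanderkam} obtained a longer range for independence over $\Q$. However, the criterion on $X_0(N)$ must fail once $d$ exceeds the genus, which is about $N/12$ for $N$ prime, so it can never give a sublinear bound. We obtain one by working on $X_1(N)$.

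Write $E(K)'_\tors$ for the prime-to-$p$ part of $E(K)_\tors$.

\begin{thm}
\label{thm:ramified}
Let $p$ be a prime. Let $\mathcal{T}_p(d)$ be the maximum of $\#E(K)'_\tors$ over all number fields $K$ of degree $d$ in which $p$ is totally ramified and all elliptic curves $E/K$. There is an effective constant $C_p$ such that, for $d\ge 3$,
$$
\sqrt{12d}-2<\mathcal{T}_p(d)\le C_p\,d^{3/4}.
$$
\end{thm}

The theorem applies to every field generated by a root of a $p$-Eisenstein polynomial. For these fields, it gives the first bound of Hindry and Silverman for prime-to-$p$ torsion, and the bound of Derickx and Stoll, unconditionally and with a power to spare. The $p$-part has to be removed, since it can be as large as $d$ (Example \ref{exmp:p-part}). The lower bound is elementary, and the upper bound is a case of Theorem \ref{thm:general}.

\subsection{Several primes above $p$}
Total ramification enters through two of its consequences:
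\begin{enumerate}
\item \label{part:small} the residue fields above $p$ are small;
\item \label{part:few} there is only one prime above $p$.
\end{enumerate}
Condition \eqref{part:small} places all the conjugates of the relevant point of $X_1(N)$ in the residue discs of rational cusps. Condition \eqref{part:few} says that only one such disc occurs. Relaxing the first changes the constant, and relaxing the second changes the exponent. The result is a statement about every number field.

\begin{thm}
\label{thm:general}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Let $p$ be a prime with at most $k$ primes of $K$ above it, and let $Q=\prod_{\p\mid p}\Nm\p$.
\begin{enumerate}
\item There is an effective constant $C(p,k)$ such that
$$
\#E(K)'_\tors\le C(p,k)\,Q\,d^{3k/(3k+1)}.
$$
\item There is an effective constant $C(k)$ such that every prime $N$ dividing $\#E(K)_\tors$ satisfies
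$$
N\le\max\Big\{\max_{\p\mid p}\big(1+\sqrt{\Nm\p}\big)^2,\ C(k)\,d^{3k/(3k+1)}\Big\}.
$$
\end{enumerate}
\end{thm}

For example, take an infinite Galois extension of a number field in which the inertia groups above $p$ are open. Then there is an $\epsilon>0$ such that the prime-to-$p$ torsion of all elliptic curves over its subfields of degree $d$ is $O(d^{1-\epsilon})$.

\subsection{Orders of vanishing at the cusps}
\label{sec:vanishing}
Let $V_N\subset S_2(\Gamma_1(N))$ be the span of the forms $g(nz)$, where $g$ is a newform of level $N'\mid N$ with $L(g,1)\ne0$ and $n\mid N/N'$. Let $\Delta=(\Z/N\Z)^\times/\{\pm1\}$. For $a\in\Delta$ and $f$ of weight $2$, put $f_a=\dia{a}^{-1}f$. We prove Kamienny's criterion in the following form.

\begin{thm}
\label{thm:forms}
For every integer $k\ge1$ and every prime $\ell$ there is an effective constant $c(k,\ell)>0$ with the following property. Let $N\ge5$ be prime to $\ell$, let $A\subset\Delta$ be a set of at most $k$ elements containing $1$, and let $m$ be an integer with
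$$
1\le m\le c(k,\ell)\,N^{1+\frac1{3k}}.
$$
Then there is an $f\in V_N$ such that
$$
f\in q^m+q^{m+1}\Z\lb q\rb
\quad\text{and}\quad
f_a\in q^{m+1}\Z\lb q\rb \ \text{ for all } a\in A\setminus\{1\}.
$$
\end{thm}

For $N$ prime, it follows that the first $cN^{4/3}$ Hecke translates of the winding element of $X_1(N)$ are independent modulo every prime, where $c>0$ is absolute (Remark \ref{rem:winding}).

The forms are explicit. By a theorem of Borisov and Gunnells \cite{BG}, a product $s_us_v$ of two standard Eisenstein series of weight one lies in $V_N$, up to an Eisenstein series. For suitable polynomials $R=\sum R_{u,v}X^uY^v$ of degree less than $N$ in each variable, one has
$$
\sum_{u,v}R_{u,v}s_us_v=\sum_{x,y\ne0}\frac{R(q^x,q^y)}{(1-q^{Nx})(1-q^{Ny})}.
$$
Suppose that the exponents of $R$ stay well away from $0$ and $N$. Then only the pairs $(x,y)$ of size $O(L)$, where $L=m/N$, affect the first $m$ coefficients. Each unwanted pair is removed by giving $R$ a factor $1-X^yY^{-x}$. There are $O(L^2)$ such factors, each of degree $O(L)$, so there is room for all of them as long as $L^3$ is small compared with $N$. This accounts for the exponent $4/3$. Products of binomials of this kind are familiar in discrete tomography, where they describe the arrays whose line sums vanish in given directions \cite{HT}.

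The passage from Theorem \ref{thm:forms} to Theorem \ref{thm:general} is the method of Mazur, Kamienny and Merel. It was carried over to $X_1(N)$ by Parent \cite{parent2000}, using a theorem of Kato \cite{kato}. We phrase it in terms of $p$-adic integrals, as Siksek \cite{siksek} and Yap \cite{yap} do in related settings.

\subsection{Further questions}
We do not determine the growth of $\mathcal{T}_p(d)$. Theorem \ref{thm:ramified} only places its exponent between $1/2$ and $3/4$, and the second question of Hindry and Silverman suggests $1/2$. That would follow from Theorem \ref{thm:forms} for $k=1$ in the range $m\le N^{2-\epsilon}$, which the construction above cannot reach.

We also do not improve the known bounds for arbitrary number fields, since both $k$ and $Q$ may be large. It would already be interesting to make the exponent in Theorem \ref{thm:general} independent of $k$. Its dependence on $k$ comes from a single use of Minkowski's theorem, in \eqref{eq:step}.

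\subsection{Structure of the paper}
Section \ref{sec:eis} collects what we need about products of Eisenstein series. Section \ref{sec:construction} constructs the forms of Theorem \ref{thm:forms}. Section \ref{sec:torsion} contains the applications to torsion.

\section{Products of Eisenstein series}
\label{sec:eis}

\subsection{Setup}
Fix $N\ge5$. For an integer or a residue class $u$, let $\|u\|$ be the distance from $u$ to $N\Z$. Write $\co_n(F)$ for the coefficient of $q^n$ in $F$, with $\co_n(F)=0$ if $n\notin\Z$, and write $\ord(F)$ for the order of $F$ in $q$. If $F\in M_w(\Gamma_1(N))$ and $\ell\nmid N$ is prime, then
\begin{equation}
\label{eq:hecke}
\co_n(T_\ell F)=\co_{n\ell}(F)+\ell^{w-1}\co_{n/\ell}(\dia{\ell}F).
\end{equation}

For $0<u<N$, let $\psi_u$ be the indicator function of $u+N\Z$ minus that of $-u+N\Z$, and set
$$
s_u=\frac12-\frac uN+\sum_{n\ge1}q^n\sum_{r\mid n}\psi_u(r).
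$$
We regard the index $u$ as a nonzero class modulo $N$. These are Hecke's Eisenstein series of weight one on $\Gamma_1(N)$, and $\dia{a}^{-1}s_u=s_{au}$. Let $W$ be their span. Comparing coefficients in \eqref{eq:hecke} shows that
\begin{equation}
\label{eq:weight one}
T_\ell=1+\dia{\ell}\quad\text{on }W.
\end{equation}
The series denoted $s_{b/N}$ in \cite{BG} is $-\sum_ue^{2\pi ibu/N}s_u$, so those series also span $W$. Let $\cE_N\subset M_2(\Gamma_1(N))$ be the space of Eisenstein series. We need one inclusion of the main theorem of \cite{BG}.

\begin{thm}[Borisov--Gunnells]
\label{thm:BG}
If $s,s'\in W$, then $ss'\in V_N\oplus\cE_N$.
\end{thm}

\subsection{Removing the Eisenstein part}
Fix a prime $\ell\nmid N$. Define integers $\pi_{n,i,j}$ by
\begin{align*}
\Pi(T,\alpha,\beta)&=(T-1-\ell\alpha\beta)(T-\alpha\beta-\ell)(T-\alpha-\ell\beta)(T-\beta-\ell\alpha)\\
&=\sum_{n,i,j}\pi_{n,i,j}T^n\alpha^i\beta^j.
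\end{align*}
Note that $\pi_{4,0,0}=1$, and that $\pi_{n,i,j}=0$ unless $i,j\le4-n$.

\begin{lem}
\label{lem:cuspidal}
For all $s,s'\in W$, the form
$$
\sum_{n,i,j}\pi_{n,i,j}\,T_\ell^n\big(\dia{\ell}^is\cdot\dia{\ell}^js'\big)
$$
lies in $V_N$.
\end{lem}

\begin{proof}
By bilinearity, we may assume that $\dia{\ell}s=\alpha s$ and $\dia{\ell}s'=\beta s'$ with $\alpha,\beta\in\C$. The form is then $\Pi(T_\ell,\alpha,\beta)(ss')$. It lies in $V_N\oplus\cE_N$ by Theorem \ref{thm:BG}, so it is enough to show that it is cuspidal.

Let $F\in M_w(\Gamma_1(N))$ and let $(b,c)\in(\Z/N\Z)^2$ have order $N$. Let $C_F(b,c)$ be the constant term of $F|_w\gamma$, for any $\gamma\in\SL_2(\Z)$ whose first column reduces to $(b,c)$. This is well defined, and $C_F(b+c,c)=C_F(b,c)$ and $C_{FF'}=C_FC_{F'}$. Define operators on functions of $(b,c)$ by
$$
(\sigma C)(b,c)=C(b,\ell c),\qquad(\tau C)(b,c)=C(\ell^{-1}b,c).
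$$
They commute, have finite order, and respect products. We claim that
\begin{equation}
\label{eq:constant terms}
C_{\dia{\ell}F}=\sigma\tau C_F,\qquad C_{T_\ell F}=(\sigma+\ell^{w-1}\tau)C_F.
\end{equation}
The first formula is immediate from the definition of $\dia{\ell}$. For the second, write $T_\ell F=\ell^{w/2-1}\sum_\xi F|_w\xi$. Here $\xi$ runs over the integral matrices of determinant $\ell$ congruent to $\left(\begin{smallmatrix}1&*\\0&\ell\end{smallmatrix}\right)$ modulo $N$, up to left multiplication by $\Gamma_1(N)$. Write $\xi\gamma=\gamma'\xi'$ with $\gamma'\in\SL_2(\Z)$ and $\xi'$ in Hermite normal form. Each of the $\ell+1$ normal forms occurs once. For $\ell$ of them the diagonal is $(1,\ell)$, the first column of $\gamma'$ is $(b+*c,\ell c)$ modulo $N$, and the contribution is $\ell^{-1}C_F(b,\ell c)$. For the last one the diagonal is $(\ell,1)$, the first column of $\gamma'$ is $(\ell^{-1}b+*c,c)$, and the contribution is $\ell^{w-1}C_F(\ell^{-1}b,c)$. This proves the claim.

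By \eqref{eq:weight one} and \eqref{eq:constant terms}, $(\sigma+\tau)C_s=(1+\alpha)C_s$ and $\sigma\tau C_s=\alpha C_s$. Hence $C_s$ is a sum of joint eigenfunctions of $(\sigma,\tau)$ with eigenvalues $(1,\alpha)$ and $(\alpha,1)$. The same holds for $C_{s'}$ with $\beta$ in place of $\alpha$. So the only eigenvalues occurring in $C_{ss'}$ are
$$
(1,\alpha\beta),\quad(\alpha\beta,1),\quad(\alpha,\beta),\quad(\beta,\alpha).
$$
It follows that $\Pi(\sigma+\ell\tau,\alpha,\beta)$ kills $C_{ss'}$, and the lemma follows from \eqref{eq:constant terms}.
\end{proof}

\subsection{The $q$-expansion}
Call a polynomial $R=\sum R_{u,v}X^uY^v\in\Z[X,Y]$ \emph{admissible} if it is divisible by $(1-X)^2(1-Y)^2$ and all its monomials satisfy $0<u,v<N$. For such an $R$, put $F(R)=\sum R_{u,v}s_us_v$.

\begin{lem}
\label{lem:formula}
If $R$ is admissible, then
$$
F(R)=\sum_{x,y\in\Z\setminus\{0\}}F_{x,y}(R),
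\qquad\text{where}\quad
F_{x,y}(R)=\frac{R(q^x,q^y)}{(1-q^{Nx})(1-q^{Ny})}.
$$
Each $F_{x,y}(R)$ lies in $\Z\lb q\rb$, and its order is at least the minimum of $|x|\,\|u\|+|y|\,\|v\|$ over the monomials $X^uY^v$ of $R$.
\end{lem}

\begin{proof}
For $x>0$ there is an identity
\begin{equation}
\label{eq:negative}
\frac{q^{-ux}}{1-q^{-Nx}}=-\frac{q^{(N-u)x}}{1-q^{Nx}}.
\end{equation}
It gives the last sentence of the lemma, and it shows that
$$
s_u=\frac12-\frac uN+\sum_{x\ne0}\frac{q^{ux}}{1-q^{Nx}}.
$$
Since $(1-X)^2$ divides $R$, we have $\sum_uR_{u,v}(\frac12-\frac uN)=0$ for every $v$. The same is true with $u$ and $v$ exchanged. So the constant terms of $s_u$ and $s_v$ contribute nothing to $F(R)$, and the formula follows.
\end{proof}

\section{Cuspforms with prescribed vanishing}
\label{sec:construction}

In this section we prove Theorem \ref{thm:forms}. Fix $k$ and $\ell$, and assume $\ell\nmid N$. Implied constants, and the meaning of ``$N$ large'', depend effectively on $k$ and $\ell$ and on nothing else.

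\subsection{Choice of the leading term}
The leading term of our form will come from one monomial $X^uY^v$ and one pair $(x,y)$. We first choose these so that the same pair gives a term of much higher order at the other cusps.

\begin{lem}
\label{lem:choice}
There is a $\delta=\delta(k,\ell)\in(0,1)$ such that the following holds for $N$ large. Let $A\subset(\Z/N\Z)^\times$ be a set of at most $k$ elements containing $1$, and let $M$ be a multiple of $\ell$ with $N\log^2N\le M\le N^{4/3}$. Then there are distinct primes $x,y\ne\ell$ and positive integers $u,v\le N/8$, both prime to $\ell$, such that
\begin{enumerate}
\item \label{part:sum} $xu+yv=M$ and $xu,yv\ge M/3$;
\item \label{part:away} $\|au\|\ge\delta N$ and $\|av\|\ge\delta N$ for all $a\in A$;
\item \label{part:other} $x\|au\|+y\|av\|\ge2M$ for all $a\in A$ with $a\ne\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\in A$, let $\Lambda_a=\{(\beta,\alpha)\in\Z^2:\alpha\equiv a\beta\bmod N\}$, a lattice of index $N$. Choose a nonzero vector $(\beta_a,\alpha_a)\in\Lambda_a$ of least sup-norm with $\beta_a\ge0$, and call this norm the \emph{height} of $a$. Put $B_0=100k\ell$ and $B_{i+1}=B_i^{k+2}$. For some $B\in\{B_0,\dots,B_k\}$, no element of $A$ has height in $(B,B^{k+2}]$. Call $a$ \emph{low} if its height is at most $B$, and \emph{high} otherwise. For $N$ large and $a$ low, both $\alpha_a$ and $\beta_a$ are nonzero. Set
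$$
P=\ell\prod_{a\text{ low}}\beta_a,\qquad
\kappa=\frac1{4B},\qquad
Z=\frac M{\kappa N},\qquad
I=\Big\lfloor\frac{\kappa N}{12PZ}\Big\rfloor.
$$
Then $P\le B^k$, because $\beta_1=1$. Also $4B\log^2N\le Z\ll N^{1/3}$. So for $N$ large we have $I\ge8k$ and $I\ge\kappa N/(24PZ)$.

Let $a$ be high. Call a prime $y\in[Z,2Z]$ with $y\nmid N$ \emph{exceptional for $a$} if, for some $w\in\Z/N\Z$, the inequality
\begin{equation}
\label{eq:close}
\|w+ayPt\|<2\kappa N
\end{equation}
has more than $I/(4k)$ solutions in integers $0\le t<I$. We claim that at most one prime is exceptional for $a$.

Suppose that $y$ is exceptional. Two solutions of \eqref{eq:close} differ by some $r$ with $0<r<8k$. Let $\theta$ be a representative of $ayPr$ of least absolute value. Then $|\theta|<4\kappa N$, and $\theta\ne0$ since $yPr<N$. As $t$ runs through one class modulo $r$, the classes $w+ayPt$ lift to a progression of difference $\theta$ in an interval of length $I|\theta|/r$. This interval comes within $2\kappa N$ of at most $I|\theta|/(rN)+2$ multiples of $N$. Each multiple accounts for at most $4\kappa N/|\theta|+1\le8\kappa N/|\theta|$ solutions. Summing over the $r$ classes gives
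$$
\frac I{4k}<8\kappa I+\frac{16r\kappa N}{|\theta|}.
$$
Since $8\kappa\le1/(8k)$ and $B\ge200k$, we conclude that
$$
|\theta|<1024k^2\kappa N/I\le24576k^2PZ\le B^2PZ.
$$
Now suppose that $y_1\ne y_2$ are both exceptional, with associated pairs $(r_1,\theta_1)$ and $(r_2,\theta_2)$. Then $\theta_1y_2r_2\equiv\theta_2y_1r_1\pmod N$. Both sides are $O(N^{2/3})$, so they are equal. As $y_1>r_2$, it follows that $y_1\mid\theta_1$. As $y_1\nmid N$, the vector $(Pr_1,\theta_1/y_1)$ lies in $\Lambda_a$. Its norm is at most $B^2P\le B^{k+2}$, which is impossible because $a$ is high. This proves the claim.

Since $Z\ge\log^2N$, the number of primes in $[Z,2Z]$ that do not divide $N$ tends to infinity with $N$. Choose two of them, $x\ne y$, that are not exceptional for any high $a$. They exceed $B$, so they are prime to $P$. The integers $u$ with
$$
u\equiv1\bmod P,\qquad xu\equiv M\bmod y,\qquad M/3\le xu\le2M/3
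$$
form a progression of difference $yP\le2ZP$ that fills an interval of length at least $\kappa N/6$. So there are at least $I$ of them. Setting $v=(M-xu)/y$, we obtain pairs
$$
(u,v)=(u_0+yPt,\ v_0-xPt),\qquad0\le t<I.
$$
All of them satisfy \eqref{part:sum} and $\kappa N/6\le u,v\le\kappa N$. Moreover $\ell\nmid u$ because $\ell\mid P$, and then $\ell\nmid v$ because $\ell\mid M$. By the choice of $x$ and $y$, for at least half of the values of $t$ we have $\|au\|,\|av\|\ge2\kappa N$ for every high $a$. Fix such a $t$. Then \eqref{part:other} holds for high $a$, since $x\kappa N\ge M$.

Now let $a$ be low and let $w\in\{u,v\}$, so that $|\alpha_a|w\le N/4$. If $\beta_a\mid w$, then
$$
\|aw\|=|\alpha_a|w/\beta_a\ge\kappa N/(6B).
$$
If $\beta_a\nmid w$, choose $(w,w')\in\Lambda_a$ with $|w'|=\|aw\|$. The vector $(\beta_a,\alpha_a)$ is primitive in $\Lambda_a$, so $(w,w')$ is not proportional to it. Hence $|\beta_aw'-\alpha_aw|\ge N$, and
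$$
\|aw\|\ge3N/(4B)=3\kappa N.
$$
Thus \eqref{part:away} holds for all $a$ with $\delta=1/(24B_k^2)$. If $\beta_a>1$, then $\beta_a\nmid u$, so $x\|au\|\ge3M$. If $\beta_a=1$ and $a\ne\pm1$, then $|\alpha_a|\ge2$ and $x\|au\|+y\|av\|=|\alpha_a|M$. This proves \eqref{part:other}.
\end{proof}

\subsection{Construction}
For an admissible $R$, a unit $a$ modulo $N$, and integers $i,j\ge0$, put
$$
G_{a,i,j}=\sum_{u,v}R_{u,v}\,s_{a\ell^{-i}u}\,s_{a\ell^{-j}v}.
$$
Then $\dia{a}^{-1}G_{1,i,j}=G_{a,i,j}$ and $\dia{\ell}G_{a,i,j}=G_{a,i+1,j+1}$.

\begin{prop}
\label{prop:G}
There is a constant $c_1(k,\ell)\in(0,1]$ such that the following holds for $N$ large. Let $A\subset(\Z/N\Z)^\times$ be a set of at most $k$ elements with $1\in A$ and $-1\notin A$. Let $M$ be a multiple of $\ell$ with
$$
N\log^2N\le M\le c_1(k,\ell)\,N^{1+\frac1{3k}}.
$$
Then there is an admissible $R$ such that, for all $a\in A$ and $0\le i,j\le4$:
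\begin{enumerate}
\item \label{part:int} $G_{a,i,j}\in\Z\lb q\rb$;
\item \label{part:rest} $\ord(G_{a,i,j})>M\ell^{-\max(i,j)}$ if $(a,i,j)\ne(1,0,0)$;
\item \label{part:main} $G_{1,0,0}=q^M+O(q^{M+1})$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\delta,x,y,u,v$ from Lemma \ref{lem:choice}, and put $\delta'=\ell^{-4}\delta$. For a triple $(a,i,j)$ as in the statement, let $u^*,v^*\in(0,N)$ represent $a\ell^{-i}u$ and $a\ell^{-j}v$. Then $\|u^*\|\ge\ell^{-i}\|au\|$ and $\|v^*\|\ge\ell^{-j}\|av\|$. In particular $\|u^*\|,\|v^*\|\ge\delta'N$. We claim that
\begin{equation}
\label{eq:gain}
x\|u^*\|+y\|v^*\|\ge2M\ell^{-\max(i,j)}\qquad\text{if }(a,i,j)\ne(1,0,0).
\end{equation}
For $a\ne1$, this follows from Lemma \ref{lem:choice}\eqref{part:other}. For $a=1$, we may assume by symmetry that $i\ge j$, so that $i\ge1$. If $w\equiv u^*\pmod N$, then $\ell^iw\equiv u\pmod N$, and $\ell^iw\ne u$ because $\ell\nmid u$. Hence $\ell^i\|u^*\|\ge N-u\ge7u$. This gives \eqref{eq:gain}, since $xu\ge M/3$.

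Let $L=\lceil2M/(\delta'N)\rceil$. Let $\Sigma$ be the set of pairs of integers $(x',y')$ with
$$
0<x'\le\ell^4L,\qquad0<|y'|\le\ell^4L,\qquad xy'\ne yx'.
$$
For such a pair, let $\epsilon(x',y')$ be the sign of $xy'-yx'$. Define a Laurent polynomial
$$
D(X,Y)=(1-X)^2(1-Y)^2\prod_{(x',y')\in\Sigma}\Big(1-\big(X^{y'}Y^{-x'}\big)^{\epsilon(x',y')}\Big).
$$
It has the following properties.
\begin{enumerate}
\item[(a)] Its exponents are at most $4(\ell^4L)^3$ in absolute value.
\item[(b)] $D(q^{nx'},q^{ny'})=0$ for all $(x',y')\in\Sigma$ and all $n\in\Z$.
\item[(c)] $D(q^{nx},q^{ny})\in1+q\Z[q]$ for all $n\ge1$.
\end{enumerate}

The lattice $\Z\cdot(a)_{a\in A}+N\Z^A$ has index $N^{\#A-1}$ in $\Z^A$. By Minkowski's theorem, it contains a nonzero vector $(h_a)_{a\in A}$ with
\begin{equation}
\label{eq:step}
|h_a|\le N^{1-1/k}\quad\text{for all }a\in A.
\end{equation}
We have $h_a\equiv ah_1\pmod N$, so no $h_a$ is zero. We may assume that $h_1>0$. Put
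$$
R^*=X^{u^*}Y^{v^*}D\big(X^{\ell^{4-i}h_a},Y^{\ell^{4-j}h_a}\big),
$$
and let $R$ be the polynomial $R^*$ for the triple $(1,0,0)$.

By (a) and \eqref{eq:step}, each monomial $X^{u'}Y^{v'}$ arising in $R^*$ satisfies
$$
|u'-u^*|,\ |v'-v^*|\le4\ell^{16}L^3N^{1-1/k}.
$$
Since $L\le3c_1N^{1/(3k)}/\delta'$, we can choose $c_1=c_1(k,\ell)$ so small that the right side is at most $\delta'N/4$. Then
\begin{equation}
\label{eq:stay}
|u'-u^*|\le\tfrac14\|u^*\|,\qquad|v'-v^*|\le\tfrac14\|v^*\|.
\end{equation}
In particular $R^*$ is admissible. Modulo $N$, its exponents are those of $R$ multiplied by $a\ell^{-i}$ and $a\ell^{-j}$ respectively. Hence $G_{a,i,j}=F(R^*)$, and \eqref{part:int} follows from Lemma \ref{lem:formula}. That lemma and \eqref{eq:stay} also give
\begin{equation}
\label{eq:order}
\ord\,F_{x',y'}(R^*)\ge\tfrac34\big(|x'|\,\|u^*\|+|y'|\,\|v^*\|\big)
\end{equation}
for all nonzero $x',y'$.

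If $\max(|x'|,|y'|)>L$, then the right side of \eqref{eq:order} is at least $\frac34L\delta'N>M$. If $\max(|x'|,|y'|)\le L$, then (b) shows that $F_{x',y'}(R^*)=0$ unless
\begin{equation}
\label{eq:survivors}
x\,\ell^{4-j}y'=y\,\ell^{4-i}x'.
\end{equation}
So only the pairs satisfying \eqref{eq:survivors} contribute to $G_{a,i,j}$ modulo $q^{M+1}$. For these, $x\mid x'$ and $y\mid y'$, because $x$, $y$ and $\ell$ are distinct primes. Part \eqref{part:rest} now follows from \eqref{eq:gain} and \eqref{eq:order}.

For the triple $(1,0,0)$, the pairs satisfying \eqref{eq:survivors} are $(nx,ny)$ with $n\ne0$. If $n\ge1$, then $F_{nx,ny}(R)=q^{nM}(1+O(q))$ by (c). If $n\le-1$, then by \eqref{eq:negative} a monomial $X^{u'}Y^{v'}$ of $R$ contributes to $F_{nx,ny}(R)$ in order at least $x(N-u')+y(N-v')$. This exceeds $M$, since $u'\le\frac54u$, $v'\le\frac54v$ and $u,v\le N/8$. This proves \eqref{part:main}.
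\end{proof}

\subsection{Results}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
By taking $c(k,\ell)$ small, we make the range for $m$ empty unless $N$ is large. We also require $c(k,\ell)\le\ell^{-4}c_1(k,\ell)$.

We first construct $f$ whenever
\begin{equation}
\label{eq:long range}
N\log^2N\le m\le\ell^{-4}c_1(k,\ell)N^{1+\frac1{3k}}.
\end{equation}
Identify $A$ with a set of representatives containing $1$, and apply Proposition \ref{prop:G} with $M=\ell^4m$. By Lemma \ref{lem:cuspidal}, the form
$$
f=\sum_{n,i,j}\pi_{n,i,j}T_\ell^nG_{1,i,j}
$$
lies in $V_N$. For $a\in A$ we have $f_a=\sum\pi_{n,i,j}T_\ell^nG_{a,i,j}$.

Let $m'\ge1$. By \eqref{eq:hecke}, $\co_{m'}(T_\ell^nG_{a,i,j})$ is an integral linear combination of the numbers
$$
\co_{m'\ell^{n-2r}}(G_{a,i+r,j+r}),\qquad0\le r\le n,
$$
in which the term $r=0$ has coefficient $1$. Put $e=4-n+2r$. If $\pi_{n,i,j}\ne0$, then $i+r$ and $j+r$ are at most $\min(e,4)$. In particular $f_a\in\Z\lb q\rb$.

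Now let $m'\le m$, so that the index $m'\ell^{n-2r}$ is at most $M\ell^{-e}$. By Proposition \ref{prop:G}, every term with $e\ge1$ vanishes. The only term with $e=0$ has $(n,r,i,j)=(4,0,0,0)$. Therefore
$$
\co_{m'}(f_a)=\co_{\ell^4m'}(G_{a,0,0}).
$$
This is $1$ if $(a,m')=(1,m)$ and $0$ otherwise, as required.

It remains to treat $m<N\log^2N$. The number $Y_0=N\log^4N/m$ exceeds $\log^2N$, so there is a prime $\ell'\nmid N$ in $[Y_0,2Y_0]$. For $N$ large, $\ell'm$ satisfies \eqref{eq:long range} with $2k$ in place of $k$. Let $f'\in V_N$ be the form just constructed for the integer $\ell'm$ and the set $A\cup\ell'^{-1}A$, and put $f=T_{\ell'}f'$. For $a\in A$,
$$
\co_{m'}(f_a)=\co_{\ell'm'}(f'_a)+\ell'\,\co_{m'/\ell'}(f'_{a/\ell'}).
$$
Both terms are integers, and the second vanishes for $m'\le m$. So $f$ has the required properties.
\end{proof}

\begin{rem}
\label{rem:winding}
Let $N$ be prime, let $\bT$ be the Hecke algebra of $S_2(\Gamma_1(N))$, and let $\mathbf{e}$ be the winding element. The annihilator of $\mathbf{e}$ in $\bT$ kills $V_N$, and $\bT$ preserves the cuspforms with integer coefficients. So a relation $\sum_{n\le m}b_nT_n\mathbf{e}\in p\bT\mathbf{e}$ implies $\sum_{n\le m}b_n\co_n(f)\equiv0\pmod p$ for every $f\in V_N\cap\Z\lb q\rb$. The form of Theorem \ref{thm:forms} then gives $p\mid b_m$. Hence the elements $T_n\mathbf{e}$ with $n\le c(1,2)N^{4/3}$ are independent in $\bT\mathbf{e}/p\bT\mathbf{e}$ for every prime $p$.
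\end{rem}

\section{Torsion}
\label{sec:torsion}

\subsection{Setup}
Let $N\ge5$ be prime to $p$. Let $\cX$ be the smooth proper curve over $\Z[1/N]$ that compactifies the moduli space of elliptic curves $E'$ with an embedding $\iota:\mu_N\hookrightarrow E'$. It is a model of $X_1(N)$ in which the cusp $\infty$ is rational (see \cite[\S\S9.3 and 12.3]{DI}). The Tate curve identifies the completion of $\cX$ along $\infty$ with the formal disc in the variable $q$. The regular differentials on $\cX_\Q$ are the $\omega_f=f(q)\,dq/q$, where $f\in S_2(\Gamma_1(N))$ has rational coefficients.

The automorphisms $(E',\iota)\mapsto(E',b\iota)$ are defined over $\Z[1/N]$ and induce the diamond operators. We index them as $\phi_a$, for $a\in\Delta$, in such a way that $\phi_a^*\omega_f=\omega_{f_a}$. For $t\in\overline{\Q}_p$ with $0<|t|<1$, let $x(t)$ be the point $(\Gm/t^\Z,\mu_N)$ in the residue disc of $\infty$.

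Let $J$ be the Jacobian of $\cX_\Q$. Each $\omega_f$ defines a homomorphism $\log_f:J(\overline{\Q}_p)\to\overline{\Q}_p$, which is computed within a residue disc by termwise integration (see \cite{MP}). Thus
\begin{equation}
\label{eq:tiny}
\log_f\big(\phi_ax(t)-\phi_a\infty\big)=\sum_{m\ge1}\co_m(f_a)\frac{t^m}m.
\end{equation}

The condition $L(g,1)\ne0$ on a newform $g$ is invariant under Galois conjugation \cite{shimura}. So $V_N$ is the space of differentials of a quotient of $J$ over $\Q$, which is isogenous to a product of abelian varieties $A_g$ with $L(A_g,1)\ne0$. Kato \cite[Corollary 14.3]{kato} proved that $A_g(\Q)$ is finite for every such $g$, extending the theorem of Kolyvagin and Logachev \cite{KL} for trivial character. Therefore
\begin{equation}
\label{eq:kato}
\log_f(J(\Q))=0\quad\text{for all }f\in V_N\cap\Q\lb q\rb.
\end{equation}

\subsection{Results}
For a prime $\p$ of $K$, let $E^0(K_\p)$ be the group of points with nonsingular reduction.

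\begin{prop}
\label{prop:multiplicative}
Let $K$ be a number field of degree $d$ with at most $k$ primes above $p$. Let $E/K$ have split multiplicative reduction at each of them, and let $H\subset E(K)$ be a finite subgroup of order prime to $p$. Let $H_0\subset H$ be the subgroup generated by the groups $H\cap E^0(K_\p)$ for $\p\mid p$, and put $N=[H:H_0]$. If $N\ge5$ and $\ell$ is a prime not dividing $N$, then
$$
c(k,\ell)\,N^{1+\frac1{3k}}<2d.
$$
\end{prop}

\begin{proof}
Fix $\p\mid p$ and consider the Tate uniformization of $E$ over $K_\p$. The inverse image of $H$ in $K_\p^\times$ has the form $\mu_w\times z^\Z$ with $|z|<1$, and $\mu_w$ maps onto $H\cap E^0(K_\p)$. The inverse image of $H_0$ contains $\mu_w$, so it is $\mu_w\times z^{N\Z}$. In particular $H/H_0$ is cyclic. Put $t_\p=z^w$. Over $K_\p$, the isogeny $E/H_0\to E/H$ is the natural map
$$
\Gm/t_\p^{N\Z}\to\Gm/t_\p^\Z,
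$$
and its dual has kernel $\mu_N\subset\Gm$.

Over $K$, the kernel of the dual isogeny is Cartier dual to the constant group $H/H_0$. A choice of generator of $H/H_0$ therefore gives a point $x=(E/H,\iota)\in\cX(K)$. By the previous paragraph, $x=\phi_{a_\p}x(t_\p)$ in $\cX(K_\p)$ for some $a_\p\in\Delta$. Let $A=\{a_\p:\p\mid p\}$. The divisor
$$
\sum_{\rho:K\to\overline{\Q}_p}\rho(x)-\sum_{\p\mid p}[K_\p:\Q_p]\,\phi_{a_\p}\infty
$$
has degree zero and is defined over $\Q$. By \eqref{eq:tiny} and \eqref{eq:kato},
\begin{equation}
\label{eq:relation}
\sum_{a\in A}\sum_{m\ge1}b_{a,m}\,\co_m(f_a)=0\quad\text{for all }f\in V_N\cap\Q\lb q\rb,
\end{equation}
where $b_{a,m}=\frac1m\sum_{a_\p=a}\Tr_{K_\p/\Q_p}(t_\p^m)$.

We have $\sum_mb_{a,m}X^m=-\log\Phi_a(X)$, where
$$
\Phi_a(X)=\prod_{a_\p=a}\Nm_{K_\p/\Q_p}(1-t_\p X)\in1+pX\Z_p[X].
$$
This is a nonconstant polynomial of degree at most $d$. Write $\Phi_a=1+p^r\Psi_a$, with $r\ge1$ as large as possible subject to $\Psi_a\in X\Z_p[X]$ for all $a\in A$. The number $p^{r(n-1)}/n$ lies in $p\Z_p$ for all $n\ge2$, except when $p^r=2$ and $n=2$. So $p^{-r}\log\Phi_a\in\Z_p\lb X\rb$, and
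$$
p^{-r}\log\Phi_a\equiv
\begin{cases}
\Psi_a\pmod p&\text{if }p^r>2,\\
\Psi_a+\Psi_a^2\pmod p&\text{if }p^r=2.
\end{cases}
$$
In both cases the reductions are polynomials of degree at most $2d$, and they are not all zero. Let $m\le2d$ be the largest index for which some $p^{-r}b_{a,m}$ is a unit. Changing the generator of $H/H_0$ translates $A$, so we may assume that this happens for $a=1$.

Suppose that $2d\le c(k,\ell)N^{1+1/(3k)}$, and let $f$ be the form given by Theorem \ref{thm:forms} for $A$ and $m$. Divide \eqref{eq:relation} by $p^r$ and reduce modulo $p$. The only term that survives is $p^{-r}b_{1,m}$, which is a unit. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We use two standard facts about a prime $\p\mid p$. First, the prime-to-$p$ torsion of $E^0(K_\p)$ injects into the group of nonsingular points of the reduction. That group has order at most $(1+\sqrt{\Nm\p})^2$, and has order $\Nm\p-1$ if the reduction is split multiplicative. Second, $E^0(K_\p)$ has index at most $4$ in $E(K_\p)$ unless the reduction is split multiplicative.

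For (1), let $H=E(K)'_\tors$. If the reduction at some $\p\mid p$ is not split multiplicative, then $\#H\le16Q$. Otherwise $\#H_0\le Q$, and Proposition \ref{prop:multiplicative} with $\ell=p$ gives
$$
\#H\le Q\cdot\max\Big\{4,\ \big(2d/c(k,p)\big)^{3k/(3k+1)}\Big\}.
$$

For (2), let $H\subset E(K)$ have prime order $N$, and suppose that $N>(1+\sqrt{\Nm\p})^2$ for all $\p\mid p$. Then $N\ge7$ and $N\ne p$. The two facts show that $H_0=0$ and that the reduction is split multiplicative at every $\p\mid p$. Now apply Proposition \ref{prop:multiplicative} with $\ell=2$.
\end{proof}

\subsection{Lower bounds}
The next result is the usual Riemann--Roch construction of points of large degree (compare \cite[\S3]{DS}), with the fiber chosen to be totally ramified.

\begin{prop}
\label{prop:lower}
Let $N\ge5$ be prime to $p$, and let $d\ge N^2/12$. Then there is a number field $K$ of degree $d$ in which $p$ is totally ramified, and an elliptic curve over $K$ with a rational point of order $N$.
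\end{prop}

\begin{proof}
The genus $g$ of $X_1(N)$ is at most $N^2/24$, so $d\ge2g$. Hence $\mathcal{O}((d-1)\infty)$ has no $H^1$ on either fiber of $\cX$ over $\Z_{(p)}$. It follows that there is a function $\varphi\in q^{-d}(1+q\Z_{(p)}\lb q\rb)$ on $\cX_\Q$ whose only pole is $\infty$.

By Weierstrass preparation, $1/\varphi-p$ is a unit in $\Z_p\lb q\rb$ times an Eisenstein polynomial of degree $d$. Its roots give $d$ distinct noncuspidal points in the residue disc of $\infty$, all conjugate over $\Q_p$. Since $\varphi$ has degree $d$, they make up the whole fiber $\varphi=1/p$. So this fiber is a closed point $(E',\iota)$ whose residue field $K$ has degree $d$ and is totally ramified at $p$. The curve $E'/\iota(\mu_N)$ contains the constant group $E'[N]/\iota(\mu_N)\cong\Z/N\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ramified}]
The upper bound is Theorem \ref{thm:general}(1) with $k=1$ and $Q=p$. For the lower bound, at least one of $\lfloor\sqrt{12d}\rfloor$ and $\lfloor\sqrt{12d}\rfloor-1$ is prime to $p$, and both are at least $5$. Apply Proposition \ref{prop:lower} to it.
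\end{proof}

\begin{exmp}
\label{exmp:p-part}
Let $E$ be the curve $y^2=x^3-x$, and let $K=\Q(E[2^n])$. Since $E$ has complex multiplication by $\Z[i]$, the degree $d$ of $K$ divides $2\cdot\#(\Z[i]/2^n)^\times=4^n$. It tends to infinity with $n$. The field $K$ is unramified at every odd prime, so each of its quadratic subfields is ramified at $2$. An inertia group at $2$ therefore lies in no maximal subgroup of the $2$-group $\mathrm{Gal}(K/\Q)$, and so $2$ is totally ramified in $K$. But $\#E(K)_\tors\ge4^n\ge d$. Thus the upper bound of Theorem \ref{thm:ramified} is false for the full torsion subgroup.
\end{exmp}

\begin{thebibliography}{DKSS23}

\bibitem[BG01]{BG}
Lev~A. Borisov and Paul~E. Gunnells.
\newblock Toric modular forms and nonvanishing of $L$-functions.
\newblock {\em J. Reine Angew. Math.}, 539:149--165, 2001.

\bibitem[CP18]{CP}
Pete~L. Clark and Paul Pollack.
\newblock Pursuing polynomial bounds on torsion.
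\newblock {\em Israel J. Math.}, 227:889--909, 2018.

\bibitem[DI95]{DI}
Fred Diamond and John Im.
\newblock Modular forms and modular curves.
\newblock In {\em Seminar on Fermat's Last Theorem}, volume~17 of {\em CMS Conf. Proc.}, pages 39--133. Amer. Math. Soc., 1995.

\bibitem[DKSS23]{DKSS}
Maarten Derickx, Sheldon Kamienny, William Stein, and Michael Stoll.
\newblock Torsion points on elliptic curves over number fields of small degree.
\newblock {\em Algebra Number Theory}, 17:267--308, 2023.

\bibitem[DS25]{DS}
Maarten Derickx and Michael Stoll.
\newblock Prime order torsion on elliptic curves over number fields. Part I: Asymptotics.
\newblock Preprint, arXiv:2505.14109, 2025.

\bibitem[HS99]{HS}
Marc Hindry and Joseph~H. Silverman.
\newblock Sur le nombre de points de torsion rationnels sur une courbe elliptique.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 329:97--100, 1999.

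\bibitem[HT01]{HT}
Lajos Hajdu and Rob Tijdeman.
\newblock Algebraic aspects of discrete tomography.
\newblock {\em J. Reine Angew. Math.}, 534:119--128, 2001.

\bibitem[Kam92]{kamienny}
Sheldon Kamienny.
\newblock Torsion points on elliptic curves over fields of higher degree.
\newblock {\em Internat. Math. Res. Notices}, (6):129--133, 1992.

\bibitem[Kat04]{kato}
Kazuya Kato.
\newblock $p$-adic Hodge theory and values of zeta functions of modular forms.
\newblock {\em Ast\'erisque}, 295:117--290, 2004.

\bibitem[KL89]{KL}
V.~A. Kolyvagin and D.~Yu. Logachev.
\newblock Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties.
\newblock {\em Algebra i Analiz}, 1(5):171--196, 1989.

\bibitem[Maz78]{mazur}
Barry Mazur.
\newblock Rational isogenies of prime degree.
\newblock {\em Invent. Math.}, 44:129--162, 1978.

\bibitem[Mer96]{merel}
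Lo\"{\i}c Merel.
\newblock Bornes pour la torsion des courbes elliptiques sur les corps de nombres.
\newblock {\em Invent. Math.}, 124:437--449, 1996.

\bibitem[MP12]{MP}
William McCallum and Bjorn Poonen.
\newblock The method of Chabauty and Coleman.
\newblock In {\em Explicit methods in number theory}, volume~36 of {\em Panor. Synth\`eses}, pages 99--117. Soc. Math. France, 2012.

\bibitem[Par99]{parent1999}
Pierre Parent.
\newblock Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres.
\newblock {\em J. Reine Angew. Math.}, 506:85--116, 1999.

\bibitem[Par00]{parent2000}
Pierre Parent.
\newblock Torsion des courbes elliptiques sur les corps cubiques.
\newblock {\em Ann. Inst. Fourier (Grenoble)}, 50(3):723--749, 2000.

\bibitem[Shi77]{shimura}
Goro Shimura.
\newblock On the periods of modular forms.
\newblock {\em Math. Ann.}, 229:211--221, 1977.

\bibitem[Sik09]{siksek}
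Samir Siksek.
\newblock Chabauty for symmetric powers of curves.
\newblock {\em Algebra Number Theory}, 3:209--236, 2009.

\bibitem[Van00]{vanderkam}
Jeffrey~M. VanderKam.
\newblock Linear independence of Hecke operators in the homology of $X_0(N)$.
\newblock {\em J. London Math. Soc. (2)}, 61:349--358, 2000.

\bibitem[Yap26]{yap}
Jit~Wu Yap.
\newblock A new proof of Merel's uniform boundedness theorem.
\newblock Preprint, arXiv:2611.39721, 2026.

\end{thebibliography}

\end{document}
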